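\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lcm}{lcm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Artin groups of FC-type as virtual subgroups\\ of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an Artin group of FC-type has a finite index subgroup that embeds in a right-angled Artin group if and only if every triangle of its defining graph has at least two edges labeled by $2$. This answers a question of Antol\'in and Foniqi, and extends their Tits alternative from even labels to all such graphs. For even labels we also determine exactly when their bound on the index is optimal.
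\end{abstract}

\section{Introduction}

An {\it Artin--Tits system} $\Gamma=((V,E),m)$ consists of a finite simplicial graph $(V,E)$ and a labeling $m\colon E\to\{2,3,\dots\}$. It defines the {\it Artin--Tits group}
$$G_\Gamma=\langle\, V\mid \mathrm{prod}(s,t,m(e))=\mathrm{prod}(t,s,m(e)) \text{ for } e=\{s,t\}\in E\,\rangle,$$
where $\mathrm{prod}(s,t,k)$ is the alternating word $sts\cdots$ with $k$ letters. Adding the relations $s^2=1$ gives the Coxeter group $W_\Gamma$.

The system is {\it even} if all its labels are even. If all labels equal $2$, then $G_\Gamma$ is a {\it right-angled Artin--Tits group} (RAAG). The system is of {\it FC-type} if every complete subgraph defines a finite Coxeter group. The labels of a triangle are then $(2,2,k)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$.

We call $\Gamma$ a {\it DFC system} (for dihedral FC-type) if each of its triangles has at least two edges labeled by $2$. These systems are of FC-type, and they include all triangle-free graphs with arbitrary labels. The even DFC systems are exactly the even systems of FC-type, known as {\it EAFC systems}.

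Write $\F_2$ for the free group of rank $2$. A group is {\it large} if some finite index subgroup maps onto $\F_2$. It satisfies the {\it strongest Tits alternative} if each of its subgroups is free abelian of finite rank or maps onto $\F_2$. Antol\'in and Minasyan \cite{AM} proved this alternative for RAAGs. Antol\'in and Foniqi \cite[Theorem 1.1]{AF} showed that in an EAFC group it holds for a normal subgroup of index at most $\prod_{e\in E}\frac{m(e)}{2}$. They left open whether EAFC groups virtually embed in RAAGs, and whether their bound is optimal.

Our main theorem answers the first question, for the whole FC-type family.

\begin{theorem}\label{thm: main}
Let $\Gamma$ be a system of FC-type. Then $G_\Gamma$ has a finite index subgroup $G_0$ that embeds in a finitely generated RAAG if and only if $\Gamma$ is a DFC system.

If $\Gamma$ is an EAFC system, one can take $G_0$ normal and of index dividing $\prod_{e\in E}\frac{m(e)}{2}$.
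\end{theorem}

In the even case $G_0$ is the subgroup constructed in \cite[Lemma 2.8]{AF}, so the stronger conclusion costs nothing in the index. In general we may replace $G_0$ by its normal core. Then \cite{AM}, and the linearity of RAAGs over $\Z$ \cite{HsuWise}, give the next statement.

\begin{cor}\label{cor: Tits}
Let $G$ be the group of a DFC system, for instance any triangle-free Artin--Tits group. Then $G$ has a normal subgroup $G_0$ of finite index such that every $H\leqslant G$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $H\cap G_0$ is free abelian of finite rank;
\item[(b)] $H\cap G_0$ maps onto $\F_2$.
\end{enumerate}
Thus each subgroup of $G$ is virtually abelian or large. Moreover, $G$ is linear over $\Z$, and hence residually finite.
\end{cor}

We turn to the second question. For an EAFC system put $n_e=m(e)/2$, and let $\iota(\Gamma)$ be the least index of a subgroup of $G_\Gamma$ satisfying the strongest Tits alternative. A possibly empty set of vertices is a {\it clique} if its elements are pairwise adjacent, and is {\it independent} if no two of them are adjacent.

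\begin{theorem}\label{thm: index}
Let $\Gamma$ be an EAFC system.
\begin{enumerate}
\item[{\rm (1)}] If a finite index subgroup of $G_\Gamma$ satisfies the strongest Tits alternative, then its index is a multiple of $\prod_{e\subseteq K}n_e$ for every clique $K$.
\item[{\rm (2)}] Let $I_1,\dots,I_r\subseteq V$ be independent sets and $k_1,\dots,k_r$ positive integers. Suppose that each edge $e$ with $n_e>1$ meets some $I_j$ with $n_e\mid k_j$. Then the strongest Tits alternative holds for a normal subgroup of index dividing $k_1\cdots k_r$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor: optimal}
Let $\Gamma$ be an EAFC system. Then $\iota(\Gamma)=\prod_{e\in E}n_e$ if and only if $e\cup e'$ is a clique for all edges $e,e'$ with $\gcd(n_e,n_{e'})>1$. If $\Gamma$ is bipartite, then $\iota(\Gamma)=\lcm\{n_e\mid e\in E\}$. Both statements remain true if only normal subgroups are allowed.
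\end{cor}

For the complete bipartite graph on $r+r$ vertices with all labels $4$, the optimal index is therefore $2$, whereas the product is $2^{r^2}$.

Haglund and Wise asked whether Artin--Tits groups are virtually special, that is, whether they virtually embed in RAAGs \cite[Problem 9.4]{HWcox}. For trees this follows from the work on graph manifolds in \cite{Liu,PW}. Haettel \cite{HaettelTF} constructed proper actions on CAT(0) cube complexes for several triangle-free families, including all triangle-free graphs without a label $3$. In general no cocompact such action exists, even virtually \cite{HaettelCC}. Residual finiteness was proved for EAFC groups by Blasco-Garc\'ia, Mart\'inez-P\'erez and Paris \cite{BMP}, and by Goldman \cite{Goldman} for triangle-free graphs in which no $4$-cycle has all its labels equal to $2$. The classical Tits alternative for FC-type is due to Martin and Przytycki \cite{MP}.

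In the negative direction, Wu and Ye \cite{WuYe} have shown that pure braid groups are in general not virtually special. The triangles $(2,3,3)$ and $(2,3,4)$ define groups commensurable with the braid group on four strands, and we claim no priority for the ``only if'' part of Theorem \ref{thm: main} in those cases. We give a proof that covers the three exceptional triangles at once.

The embedding is built in two steps. The first is a criterion that reduces injectivity to a double coset condition on cliques. It is an algebraic form of the local isometry argument of Haglund and Wise \cite{HWspecial}, applied to the Deligne complex of Charney and Davis \cite{CD}. The second step verifies this condition by retracting onto two-generator parabolic subgroups. With odd labels such retractions need not exist, and we construct them on a finite index subgroup.

Three problems are not settled here: the Tits alternative of Corollary \ref{cor: Tits} for the remaining groups of FC-type, the same alternative for even groups not of FC-type, and the exact value of $\iota(\Gamma)$ for an arbitrary EAFC system.

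Section \ref{sec: prelim} fixes notation and describes the two-generator groups. Section \ref{sec: criterion} contains the embedding criterion, and Section \ref{sec: retractions} applies it to DFC systems. Section \ref{sec: spherical} completes the proof of Theorem \ref{thm: main}. Section \ref{sec: index} proves Theorem \ref{thm: index} and Corollary \ref{cor: optimal}.

\section{Preliminaries and notation}
\label{sec: prelim}

We abbreviate $G=G_\Gamma$ and $W=W_\Gamma$. For $S\subseteq V$, the {\it standard parabolic subgroups} generated by $S$ are denoted $G_S$ and $W_S$. Their conjugates are called {\it parabolic}. They are the Artin--Tits and Coxeter groups of the subsystem induced on $S$ \cite{Lek,Humphreys}. We write $S-s$ for $S\setminus\{s\}$. If $\Gamma$ is even, killing the generators outside $S$ defines a retraction $\rho_S\colon G\to G_S$.

An edge is {\it heavy} if its label is greater than $2$. In a DFC system the heavy edges inside a clique $K$ are pairwise disjoint. So $K$ is partitioned into {\it blocks}, each a heavy edge or a single vertex, and $G_K$ is the direct product of the groups of its blocks.

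The RAAG on a possibly infinite graph $\Lambda$ is denoted $R_\Lambda$. We use the following form of the solution to its word problem (see \cite{Charney}).

\begin{lemma}\label{lem: cancellation}
A non-empty word representing $1$ in $R_\Lambda$ has a subword $\theta^{\epsilon}w\theta^{-\epsilon}$, where $\theta$ is a vertex, $\epsilon=\pm1$, and all vertices occurring in $w$ are adjacent to $\theta$.
\end{lemma}

Suppose that a group $A$ acts on $\Lambda$. Then $R_\Lambda\rtimes A$ is obtained from $A$ by adjoining one vertex from each orbit, required to commute with its stabilizer, and imposing one commutation relation for each orbit of edges. Indeed, all other generators and relations are $A$-conjugates of these.

\subsection{Dihedral groups}

Let $D=\langle a,b\rangle$ be the Artin--Tits group of an edge with label $m\geq3$. If $m=2n$, put $x=ab$ and $z=x^n$. Then $D=\langle a,x\mid [a,x^n]=1\rangle$, the element $z$ is central, and
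$$\ol D:=D/\langle z\rangle=\langle a\rangle*\langle x\mid x^n=1\rangle .$$

\begin{lemma}\label{lem: dihedral}
The group $D$ has a normal subgroup $N=F\times\Z$ of finite index, with $F$ free of finite rank, such that
\begin{enumerate}
\item[{\rm (1)}] $N\cap\langle a\rangle$ and $N\cap\langle b\rangle$ are generated by two different members of a basis of $F$;
\item[{\rm (2)}] the images of $\langle a\rangle$ and $\langle b\rangle$ in $D/N$ intersect trivially.
\end{enumerate}
If $m=2n$, one can take for $N$ the kernel of $D\to\Z/n$, $a\mapsto0$, $b\mapsto1$.
\end{lemma}

\begin{proof}
Let $m=2n$ and let $N$ be this kernel, so that (2) is clear. As in \cite[Lemma 2.5]{AF}, the group $N/\langle z\rangle$ is free on the images of $a_i=x^iax^{-i}$, $0\leq i<n$. Since
$$b^n=(a^{-1}x)^n=a_0^{-1}a_1^{-1}\cdots a_{n-1}^{-1}z,$$
it is also free on the images of $a_0,\dots,a_{n-2},b^n$. These elements therefore freely generate a subgroup $F$ with $N=F\times\langle z\rangle$. As $n\geq2$, they include $a$ and $b^n$.

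Let $m$ be odd, and let $N$ be the kernel of the map onto the Coxeter group. Again (2) is clear. By \cite{Brieskorn}, $N$ is the fundamental group of the complement in $\C^2$ of the $m$ complexified mirrors, based in a real chamber. The elements $a^2$ and $b^2$ are the loops that run inside the chamber to one of its two walls, go once around it, and return. Choose real coordinates $(u,v)$ in which $u=0$ is a third mirror. The map $(u,v)\mapsto(v/u,u)$ identifies the complement with $(\C\setminus Y)\times\C^*$, where $Y$ consists of $m-1$ real points. Our two loops become the standard loops in $\C\setminus Y$ around two consecutive points of $Y$. They are part of a basis of $F=\pi_1(\C\setminus Y)$.
\end{proof}

In particular $\langle a\rangle\cap\langle b\rangle=1$.

\subsection{Cocycles}

Let $G$ act on the right on a finite set $\Omega$, and let $A$ be a group. A {\it cocycle} is a map $c\colon\Omega\times G\to A$ with $c(\omega,gh)=c(\omega,g)c(\omega g,h)$. An action together with a cocycle is the same as a homomorphism from $G$ to the wreath product $A\wr\Sym(\Omega)$, whose multiplication is
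$$(p,\sigma)(p',\sigma')=\big((p_\omega\, p'_{\omega\sigma})_{\omega\in\Omega},\ \sigma\sigma'\big).$$
To define one, it is thus enough to give a permutation of $\Omega$ and values $c(\omega,s)$ for each $s\in V$, subject to the following condition. From every starting point, the two sides of each defining relation must lead to the same point and produce the same element of $A$.

\section{An embedding criterion}
\label{sec: criterion}

In this section $\Gamma$ is an arbitrary Artin--Tits system.

\begin{mydef}\label{defn: model}
A {\it model} of $G$ consists of
\begin{enumerate}
\item[(i)] a homomorphism $f\colon G\to\wh R=R_\Lambda\rtimes Q$, where $Q$ is a finite group acting on a finite graph $\Lambda$;
\item[(ii)] for each $s\in V$, a subgroup $P_s=R_{\Lambda_s}\rtimes Q_s$ containing $f(G_{V-s})$, where $\Lambda_s$ is an induced subgraph of $\Lambda$ and $Q_s\leqslant Q$ preserves $\Lambda_s$.
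\end{enumerate}
The {\it level} of the model is the kernel of the composition $G\to\wh R\to Q$. The model is {\it sharp} on a clique $K$ if, for all $g\in G_K$ and all $s,t\in V$, possibly equal,
\begin{equation}\label{eq: sharp}
f(g)\in P_sP_t\quad\Longrightarrow\quad g\in G_{K-s}\,G_{K-t}.
\end{equation}
\end{mydef}

Note that \eqref{eq: sharp} is automatic unless both $s$ and $t$ lie in $K$.

\begin{remark}\label{rem: product}
The direct product of finitely many models is a model. Its level is the intersection of their levels, and it is sharp on $K$ as soon as one factor is.
\end{remark}

\begin{theorem}\label{thm: criterion}
If a model of $G$ is sharp on every clique, then its level embeds in a finitely generated RAAG.
\end{theorem}

\begin{proof}
Consider the group
$$\wh G=\big\langle\,\wh R,\ \tau_s\ (s\in V)\ \big|\ [\tau_s,P_s]=1\ (s\in V),\ \ [\tau_s,\tau_t]=1\ (\{s,t\}\in E)\,\big\rangle .$$
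We describe it as a semidirect product in two ways.

Let $\Lambda'$ be the finite $Q$-graph obtained from $\Lambda$ by adding the vertices $(s,qQ_s)$, for $s\in V$ and $q\in Q$. We join $(s,qQ_s)$ to the vertices of $q\Lambda_s$, and to $(t,qQ_t)$ whenever $\{s,t\}\in E$. Let $\Theta$ be the $\wh R$-graph with vertices $(s,hP_s)$, for $s\in V$ and $h\in\wh R$, in which $(s,hP_s)$ is joined to $(t,h'P_t)$ when $\{s,t\}\in E$ and $hP_s\cap h'P_t\neq\emptyset$. Comparing presentations, we get
$$\wh G=R_{\Lambda'}\rtimes Q=R_\Theta\rtimes\wh R,$$
where $\tau_s$ corresponds to $(s,Q_s)$ and to $(s,P_s)$ respectively.

Put $\Phi(s)=\tau_sf(s)\tau_s^{-1}$ for $s\in V$, and $\tau_K=\prod_{t\in K}\tau_t$ for a clique $K$. If $s,t\in K$ are distinct, then $\tau_t$ commutes with $\tau_s$ and with $f(s)\in P_t$. So $\Phi(s)=\tau_Kf(s)\tau_K^{-1}$ for all $s\in K$. Taking $K$ to be an edge, we see that $\Phi$ extends to a homomorphism $G\to\wh G$. It satisfies
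\begin{equation}\label{eq: local}
\Phi(g)=\tau_Kf(g)\tau_K^{-1}\qquad\text{for } g\in G_K.
\end{equation}
Since $\Phi$ and $f$ induce the same map to $Q$, the level is sent into $R_{\Lambda'}$. It remains to prove that $\Phi$ is injective.

A {\it path} of length $n$ for $g\in G$ is a sequence of cliques $K_0,\dots,K_n$ together with elements $g_i\in G_{K_i}$, such that $K_0=K_n=\emptyset$, $g=g_0\cdots g_n$, and each symmetric difference $K_{i-1}\triangle K_i$ is a single vertex $s_i$. Any word for $g$ gives a path that alternates between $\emptyset$ and single vertices. Put
$$\epsilon_i=|K_i|-|K_{i-1}|,\qquad \theta_i=\big(s_i,\ f(g_0\cdots g_{i-1})P_{s_i}\big).$$
By \eqref{eq: local},
$$\Phi(g)=f(g_0)\,\tau_{s_1}^{\epsilon_1}f(g_1)\cdots\tau_{s_n}^{\epsilon_n}f(g_n)=\theta_1^{\epsilon_1}\cdots\theta_n^{\epsilon_n}\,f(g).$$

Suppose that $g\neq1$ and $\Phi(g)=1$. Every path for $g$ then has $n>0$ and satisfies $\theta_1^{\epsilon_1}\cdots\theta_n^{\epsilon_n}=1$ in $R_\Theta$. By Lemma \ref{lem: cancellation} there are $i<j$ such that $\theta_i=\theta_j$ and $\theta_l$ is adjacent to $\theta_i$ for all $i<l<j$. Choose the path and the pair $i<j$ so that $(n,j-i)$ is lexicographically least. Write $s=s_i$ and $t=s_{i+1}$. Observe that $K_i-s\subseteq K_{i-1}$ and $K_i-t\subseteq K_{i+1}$.

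{\bf Case 1: $j=i+1$.} Here $s=t$, $K_{i-1}=K_{i+1}$ and $f(g_i)\in P_s$. By \eqref{eq: sharp}, $g_i\in G_{K_i-s}\leqslant G_{K_{i-1}}$. Replace the terms $i-1,i,i+1$ by the single clique $K_{i-1}$ with the element $g_{i-1}g_ig_{i+1}$. This is a shorter path for $g$, a contradiction.

{\bf Case 2: $j>i+1$.} Now $\theta_i$ and $\theta_{i+1}$ are adjacent, so $\{s,t\}\in E$ and $f(g_i)\in P_sP_t$. By \eqref{eq: sharp}, $g_i=g'g''$ with $g'\in G_{K_i-s}$ and $g''\in G_{K_i-t}$. Replace $g_{i-1},g_i,g_{i+1}$ by $g_{i-1}g',\,1,\,g''g_{i+1}$. As $f(g')\in P_s$ and $f(g'')\in P_t$, no $\theta_l$ changes. So we may assume $g_i=1$.

Both $K_i\cup\{s\}$ and $K_i\cup\{t\}$ are cliques and $\{s,t\}\in E$, so $K_i\cup\{s,t\}$ is a clique. Hence so is its subset $K_{i-1}\triangle\{t\}$. Replacing $K_i$ by this subset gives a path for $g$ of the same length, in which $\theta_i$ and $\theta_{i+1}$ are interchanged. This lowers $j-i$, again a contradiction.
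\end{proof}

\section{Virtual retractions onto dihedral parabolics}
\label{sec: retractions}

Throughout this section $\Gamma$ is a DFC system. Until the final proof we fix a heavy edge $e=\{a,b\}$ and put $D=G_e$. We first construct a model of $D$ and then transfer it to $G$.

\begin{lemma}\label{lem: model of D}
The group $D$ has a model that is sharp on $e$, and whose level is the subgroup $N$ of Lemma \ref{lem: dihedral}.
\end{lemma}

\begin{proof}
Let $Q=D/N$. For $s\in e$ let $C_s=G_{e-s}$, and let $Q_s$ be its image in $Q$. Since $Q_a\cap Q_b=1$, we can choose lifts $\tilde q\in D$ of the elements $q\in Q$ so that $\tilde1=1$ and $\tilde q\in C_s$ whenever $q\in Q_s$. The cocycle $(q,g)\mapsto\tilde q\,g\,(\widetilde{qg})^{-1}$ defines a homomorphism $h\colon D\to N^Q\rtimes Q$. The basis of Lemma \ref{lem: dihedral} makes $N^Q$ a RAAG whose standard generators are permuted by $Q$. The subgroup
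$$R_s=\{p\in N^Q\mid p_q\in N\cap C_s\text{ for all }q\in Q_s\}$$
is standard parabolic and $Q_s$-invariant, and $P_s=R_s\rtimes Q_s$ contains $h(C_s)$. So we have a model of level $N$, and $P_s=h(C_s)R_s=R_sh(C_s)$.

Suppose that $h(g)\in P_sP_t$ with $s,t\in e$. Then $h(ugv)\in R_sR_t$ for some $u\in C_s$ and $v\in C_t$. In particular $ugv\in N$, so the coordinate of $h(ugv)$ at $1\in Q$ is $ugv$ itself. That coordinate lies in $C_sC_t$, and hence $g\in C_sC_t$.
\end{proof}

For the transfer we need a finite quotient of $W$. For an edge $e'$, let $T_{e'}$ be the set of the $m(e')$ reflections of the dihedral group $W_{e'}$.

\begin{lemma}\label{lem: quotient}
There is a homomorphism $\pi$ from $W$ onto a finite group $\Omega$, injective on every $W_{e'}$, such that $T=\pi(T_e)$ has the following properties.
\begin{enumerate}
\item[{\rm (1)}] $T\cap\pi(W_{V-a})=\{\pi(b)\}$ and $T\cap\pi(W_{V-b})=\{\pi(a)\}$.
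\item[{\rm (2)}] If $y\in\Omega$, $e'\in E$ and $|T\cap y\pi(T_{e'})y^{-1}|\geq2$, then $e'=e$ and $yTy^{-1}=T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $\pi=(\mu,\nu)$ for two finite quotients $\mu$ and $\nu$, and let $\Omega$ be its image.

Let $\mathcal O$ be the ring generated by the algebraic integers $2\cos(\pi/m(e'))$, $e'\in E$, where in this expression $\pi$ is the usual constant. The geometric representation \cite[Chapter 5]{Humphreys} is a faithful action of $W$ on the free $\mathcal O$-module with basis $(\alpha_s)_{s\in V}$. It preserves a symmetric bilinear form $B$ with $B(\alpha_s,\alpha_s)=2$, and is given by $s(v)=v-B(v,\alpha_s)\alpha_s$. Choose a maximal ideal of $\mathcal O$ that avoids the following finitely many non-zero elements: $2$, the number $4-B(\alpha_a,\alpha_b)^2$, and the non-zero entries of the matrices $w-1$ for $w\in\bigcup_{e'}W_{e'}$. Let $k$ be the finite residue field and $\mu\colon W\to GL(k^V)$ the reduction. It is injective on every $W_{e'}$.

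For $w\in W_{V-a}$ the row of $w-1$ indexed by $a$ is zero. So if $r\in T_e$ and $\mu(r)\in\mu(W_{V-a})$, that row of $r-1$ vanishes over $k$, and hence over $\mathcal O$. The root of $r$ is then a multiple of $\alpha_b$, that is, $r=b$. By symmetry this gives (1).

{\bf Claim.} If $y\in\mu(W)$ and $|\mu(T_e)\cap y\mu(T_e)y^{-1}|\geq2$, then $y\mu(T_e)y^{-1}=\mu(T_e)$.

{\it Proof of the Claim.} The plane $U=k\alpha_a+k\alpha_b$ is non-degenerate, so $k^V=U\oplus U^\perp$. The elements of $\mu(T_e)$ are the orthogonal reflections along certain lines of $U$, and two distinct ones have lines that span $U$. Hence $y$ preserves $U$ and $U^\perp$. The element $\mu(ab)$ is trivial on $U^\perp$ and has determinant $1$ on $U$. Every element of the orthogonal group of a non-degenerate plane centralizes or inverts the special orthogonal group. So $y$ normalizes $\langle\mu(ab)\rangle$. The two sets in the claim are then cosets of $\langle\mu(ab)\rangle$ that meet, and they coincide.

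Now let $\Gamma/e$ be the system obtained by identifying $a$ with $b$. Its labeling is well defined because, $\Gamma$ being DFC, a common neighbor of $a$ and $b$ is joined to both by the label $2$. The natural map $W\to W_{\Gamma/e}$ is constant on $T_e$ and injective on $W_{e'}$ for every $e'\neq e$. Coxeter groups are residually finite, so some finite quotient $\nu$ of $W$ has the same two properties.

We check (2). All elements of $T$ have the same second coordinate. For $e'\neq e$, distinct elements of $y\pi(T_{e'})y^{-1}$ have distinct second coordinates. So the hypothesis forces $e'=e$. The second coordinate is then constant on $T\cup yTy^{-1}$, and the claim applied to the first coordinate gives $yTy^{-1}=T$.
\end{proof}

The next construction is inspired by the canonical completion and retraction of \cite{HWspecial}, and by the retraction of pure Artin--Tits groups onto their parabolic subgroups used in \cite{CP}.

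\begin{prop}\label{prop: retraction}
There are a finite right $G$-set $\Omega$, a cocycle $c\colon\Omega\times G\to D$, subsets $\Omega_a,\Omega_b\subseteq\Omega$ and a point $o\in\Omega_a\cap\Omega_b$ such that
\begin{enumerate}
\item[{\rm (1)}] every $g\in D$ fixes $o$ and satisfies $c(o,g)=g$;
\item[{\rm (2)}] for $s\in e$, the set $\Omega_s$ is $G_{V-s}$-invariant and $c(\Omega_s\times G_{V-s})\subseteq G_{e-s}$.
\end{enumerate}
In particular, $D$ is a retract of a finite index subgroup of $G$, the stabilizer of $o$. If $\Gamma$ is even, one can take $\Omega=\{o\}$.
\end{prop}

\begin{proof}
In the even case take $c(o,g)=\rho_e(g)$. In general, let $\Omega$ and $T$ be as in Lemma \ref{lem: quotient}, and write $\bar s=\pi(s)$. Define $\kappa\colon T\to\{a,b\}\subseteq D$ by $\kappa(\bar a)=a$ and $\kappa(r)=b$ for $r\neq\bar a$. We denote the action by $*$, to distinguish it from the product in $\Omega$. For $y\in\Omega$ and $s\in V$ set
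$$\big(y*s,\ c(y,s)\big)=\begin{cases}\big(y,\ \kappa(y\bar sy^{-1})\big)&\text{if }y\bar sy^{-1}\in T,\\ (y\bar s,\ 1)&\text{otherwise.}\end{cases}$$
The element $y\bar sy^{-1}$ is unchanged when $y$ is replaced by $y\bar s$. So $(y*s)*s=y$, and $*s$ is a permutation.

We check the relation of an edge $e'=\{s,t\}$ with label $l$, starting at $y$. The coset $y\pi(W_{e'})$ is the vertex set of a $2l$-cycle whose edges alternate between the types $\{x,x\bar s\}$ and $\{x,x\bar t\}$. Mark these edges by $x\bar sx^{-1}$ and $x\bar tx^{-1}$ respectively. The marks form the set $T'=y\pi(T_{e'})y^{-1}$, and each occurs on exactly one pair of opposite edges.

{\bf Case 1: $T\cap T'=\emptyset$.} The two sides of the relation follow the two halves of the cycle from $y$ to the opposite vertex. Both produce $1$.

{\bf Case 2: $T\cap T'=\{r\}$.} Left multiplication by $r$ reflects the cycle through the midpoints of the two edges marked $r$, and preserves the types of edges. Use it to fold the cycle onto the side containing $y$. The folding turns right multiplication by $\bar s$ and $\bar t$ into $*s$ and $*t$. The steps that become stationary are exactly those across an edge marked $r$. Each of the two paths of length $l$ from $y$ to the opposite vertex has exactly one such step. So both sides end at the folded image of that vertex, and both produce $\kappa(r)$.

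{\bf Case 3: $|T\cap T'|\geq2$.} By Lemma \ref{lem: quotient}(2), $e'=e$ and $T'=T$. Both generators fix $y$, and the two sides produce $\mathrm{prod}(u,v,m(e))$ and $\mathrm{prod}(v,u,m(e))$ for some $u,v\in\{a,b\}$. These are equal in $D$, whether or not $u=v$.

Thus the action and the cocycle are well defined. Put $o=1$ and $\Omega_s=\pi(W_{V-s})$. Then (1) holds for $g=a$ and $g=b$, hence for all $g\in D$. If $y\in\Omega_s$ and $v\in V-s$, then both $y*v$ and $y\bar vy^{-1}$ lie in $\Omega_s$. Lemma \ref{lem: quotient}(1) now gives $c(y,v)\in G_{e-s}$, and (2) follows.
\end{proof}

\begin{cor}\label{cor: edge model}
The group $G$ has a model that is sharp on $e$. If $\Gamma$ is even, its level can be taken to be $\rho_e^{-1}(N)$, which has index $m(e)/2$.
\end{cor}

\begin{proof}
Let $h\colon D\to\wh R=R\rtimes Q$, with subgroups $P_a$ and $P_b$, be the model of Lemma \ref{lem: model of D}. The cocycle $h\circ c$ gives a homomorphism
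$$f\colon G\to\wh R\wr\Sym(\Omega)=R^\Omega\rtimes\big(Q\wr\Sym(\Omega)\big).$$
For $s\notin e$ let $P'_s$ be the whole group. For $s\in e$ let
$$P'_s=\{(p,\sigma)\mid \Omega_s\sigma=\Omega_s\text{ and }p_\omega\in P_s\text{ for all }\omega\in\Omega_s\}.$$
These subgroups have the form required in Definition \ref{defn: model}, and $f(G_{V-s})\leqslant P'_s$ by Proposition \ref{prop: retraction}(2).

Let $g\in D$ and $s,t\in e$. Suppose that $f(g)=(p,\sigma)(p',\sigma')$, with factors in $P'_s$ and $P'_t$. Since $g$ fixes $o$, we have $o\sigma=o\sigma'^{-1}\in\Omega_t$. Comparing the coordinates at $o$ gives $h(g)=p_o\,p'_{o\sigma}\in P_sP_t$. As $h$ is sharp on $e$, we get $g\in G_{e-s}G_{e-t}$. In the even case $f=h\circ\rho_e$, which has the stated level.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}, existence of the embedding]
For each heavy edge $e=\{a,b\}$ take the model of Corollary \ref{cor: edge model}. Since $\langle a\rangle\cap\langle b\rangle=1$, it is also sharp on $\{a\}$ and on $\{b\}$. If a vertex $s$ lies on no heavy edge, the exponent sum of $s$ is a homomorphism $G\to\Z$. Taking $Q$ and $P_s$ trivial, and $P_t=\Z$ for $t\neq s$, we get a model of level $G$ that is sharp on $\{s\}$.

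Let $f$ be the product of all these models. By Remark \ref{rem: product} it is sharp on every block of every clique $K$. We show that it is sharp on $K$. Let $g\in G_K$ and $s,t\in K$ satisfy $f(g)\in P_sP_t$, and let $S$ be the block of $K$ containing $s$. Write $g=g'g''$ with $g'\in G_{K\setminus S}\leqslant G_{K-s}$ and $g''\in G_S$. If $t\notin S$, then $g''\in G_{K-t}$. If $t\in S$, then $f(g'')=f(g')^{-1}f(g)\in P_sP_t$, so $g''\in G_{S-s}G_{S-t}$. In both cases $g\in G_{K-s}G_{K-t}$.

By Theorem \ref{thm: criterion}, the level $G_0$ of $f$ embeds in a finitely generated RAAG. It is normal and has finite index. If $\Gamma$ is even, then $G/G_0$ embeds in $\prod_{e\in E}\Z/n_e$, so the index divides $\prod_{e\in E}n_e$.
\end{proof}

\section{Irreducible spherical triangles}
\label{sec: spherical}

A system of FC-type that is not DFC contains a triangle with labels $(2,3,k)$, where $k\in\{3,4,5\}$. Let $A$ be the Artin--Tits group of this triangle. We show that no finite index subgroup of $A$ embeds in a RAAG. The strategy is to make actions on trees factor through curves, as Py does for K\"ahler groups in \cite{Py}.

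Let $M\subseteq\mathbb P^2(\C)$ be the complement of the projectivized mirrors of the finite Coxeter group of the triangle. By \cite{Brieskorn,Deligne}, the kernel of the map from $A$ to that Coxeter group is $\pi_1(M)\times\Z$, and the factor $\Z$ is its intersection with the center $Z(A)$. So $\pi_1(M)$ is isomorphic to a subgroup of $A$, and also to a finite index normal subgroup of $A/Z(A)$.

We use three known results.
\begin{enumerate}
\item[(F1)] The group $A/Z(A)$ is acylindrically hyperbolic \cite{CW}.
\item[(F2)] Infinite normal subgroups of acylindrically hyperbolic groups are acylindrically hyperbolic. Such groups are neither virtually cyclic nor direct products of two infinite groups \cite[Corollary 1.5 and Section 7]{Osin}.
\item[(F3)] Let $X$ be a smooth connected quasi-projective variety, and let $\mathcal V$ be the variety of characters $\chi\colon\pi_1(X)\to\C^*$ with $H^1(X,\C_\chi)\neq0$. Every positive-dimensional irreducible component of $\mathcal V$ through the trivial character equals $p^*\Hom(\pi_1(C),\C^*)$, for a surjective morphism $p\colon X\to C$ to a smooth curve, with connected generic fiber \cite[Section V]{Arapura}; see also \cite{ACM}.
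\end{enumerate}

\begin{lemma}\label{lem: fiber}
Let $H\leqslant\pi_1(M)$ have finite index, and let $\varphi\colon H\to F$ be an epimorphism onto a non-abelian free group. Then $\ker\varphi$ contains a non-trivial finitely generated normal subgroup of $H$.
\end{lemma}

\begin{proof}
We have $H=\pi_1(X)$ for a finite cover $X$ of $M$, and $X$ is a smooth quasi-projective surface. For every character $\chi$ of $F$, the space $H^1(F,\C_\chi)$ is non-zero and injects into $H^1(H,\C_{\chi\circ\varphi})$. So the torus $\varphi^*\Hom(F,\C^*)$ lies in a component as in (F3). Let $p\colon X\to C$ be the corresponding morphism, $Y$ a generic fiber, and $N$ the image of $\pi_1(Y)$ in $H$.

The group $N$ is finitely generated. It is normal, because $p$ is a locally trivial fibration over a Zariski open set $C^0$ and $\pi_1(p^{-1}(C^0))$ maps onto $H$. Every character of $F$ is trivial on $\varphi(N)$, so $\varphi(N)\leqslant[F,F]$. A finitely generated normal subgroup of infinite index in a free group is trivial. Hence $N\leqslant\ker\varphi$.

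The ratios of the linear forms defining the mirrors separate the points of $M$. So one of them pulls back to a regular function $X\to\C^*$ that is not constant on the curve $Y$. It has a pole at some puncture of $Y$. A loop around that puncture has non-trivial image in $\pi_1(\C^*)$, and therefore $N\neq1$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm: main}]
Suppose that $A$ virtually embeds in a RAAG $R_\Lambda$, with $\Lambda$ finite. Then some finite index normal subgroup $H$ of $\pi_1(M)$ is a subgroup of $R_\Lambda$. It is finitely generated and torsion-free. By (F1) and (F2) it is acylindrically hyperbolic, and any two of its non-trivial normal subgroups intersect non-trivially, since otherwise their direct product would be normal in $H$.

For each vertex $v$ of $\Lambda$, the group $R_\Lambda$ is an HNN extension of $R_{\Lambda-v}$ with stable letter $v$ and parabolic associated subgroup. An element that is elliptic in all the corresponding Bass--Serre trees is trivial. Indeed, conjugate it into $R_S$ with $S$ minimal. If $v\in S$, applying the retraction onto $R_S$ to a conjugation into $R_{\Lambda-v}$ contradicts minimality.

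In each of these trees choose a minimal $H$-invariant subtree, possibly a single vertex. The kernels of the actions of $H$ on these subtrees intersect trivially, so one kernel is trivial. Thus $H$ acts faithfully, minimally and without inversions on a tree $\mathcal T$, and $H\backslash\mathcal T$ is finite. Since $H$ is not virtually cyclic, $\mathcal T$ is neither a point nor a line. So all its vertices have valency at least $2$, and some vertex has valency at least $3$.

Retracts of the residually finite group $R_\Lambda$ are separable, so the edge stabilizers are separable in $H$. At one vertex of each orbit choose two outgoing edges, or three if possible. By separability, there is a finite index normal subgroup $H'$ of $H$ under which the oriented edges chosen at any one vertex lie in different orbits. The finite graph $H'\backslash\mathcal T$ then has all valencies at least $2$ and some valency at least $3$. Its fundamental group $F$ is therefore non-abelian. Let $\varphi\colon H'\to F$ be the natural epimorphism. The graph $\ker\varphi\backslash\mathcal T$ is the universal cover of $H'\backslash\mathcal T$, so it is infinite.

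Let $N\leqslant\ker\varphi$ be given by Lemma \ref{lem: fiber}. Having finite index, $H'$ also acts minimally on $\mathcal T$. If $N$ fixes a vertex, its fixed subtree is $H'$-invariant and so equals $\mathcal T$. This contradicts faithfulness. Otherwise, being finitely generated, $N$ has a unique minimal subtree and acts on it cocompactly. That subtree is $H'$-invariant, so $N\backslash\mathcal T$ is finite. This is impossible because $N\leqslant\ker\varphi$.
\end{proof}

\section{The index in the even case}
\label{sec: index}

In this section $\Gamma$ is an EAFC system. We use that parabolic subgroups of $G$ are closed under taking roots \cite[Theorem 1.3]{AF}. In particular $G$ is torsion-free, so by Corollary \ref{cor: Tits} its abelian subgroups are free abelian of finite rank.

The next proposition follows the induction in \cite[Section 5]{AF}, with a map to a RAAG in place of the analysis of graphs of groups given there.

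\begin{prop}\label{prop: abelian}
Let $H\leqslant G$ be a subgroup that does not map onto $\F_2$. If $\rho_e(H)$ is abelian for every heavy edge $e$, then $H$ is abelian.
\end{prop}

\begin{proof}
We use induction on $|V|$. If $V$ is a clique, then $G$ is the direct product of the groups of its blocks and the claim is clear. Otherwise choose non-adjacent vertices $u\neq v$, and let $\mathcal T$ be the Bass--Serre tree of $G=G_{V-u}*_{G_{V-u-v}}G_{V-v}$. Orient its edges towards the cosets of $G_{V-v}$. By induction $\rho_{V-u}(H)$ and $\rho_{V-v}(H)$ are abelian. So $\psi=(\rho_{V-u},\rho_{V-v})$ maps $H$ onto a free abelian group $Z$ of finite rank. Since $\rho_S$ is injective on each conjugate of $G_S$, the map $\psi$ is injective on vertex stabilizers.

Let $\mathcal E$ be a set of representatives of the $H$-orbits of edges. For $\eta\in\mathcal E$ with stabilizer $H_\eta$, let $Z_\eta$ be the quotient of $Z/\psi(H_\eta)$ by its torsion subgroup. The group $Z$ acts by translations on $X=\bigsqcup_{\eta\in\mathcal E}Z_\eta$. Label the edge $h\eta$ by the image of $\psi(h)$ in $Z_\eta\subseteq X$. This labeling is equivariant.

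Distinct edges at a vertex have distinct labels. Indeed, two edges at a vertex with the same label have the form $\xi$ and $h\xi$, where $h\in H$ fixes the vertex and $\psi(h^k)\in\psi(H_\xi)$ for some $k\geq1$. By injectivity $h^k$ fixes $\xi$, and by root closure so does $h$.

Fix a vertex $o$, and let $w(h)$ be the element of the free group $F(X)$ read along the geodesic from $o$ to $ho$. The map $h\mapsto(w(h),\psi(h))$ is a homomorphism $H\to F(X)\rtimes Z$. It is injective, because geodesics read reduced words and $\psi$ is injective on the stabilizer of $o$.

Suppose that $H$ contains a commutator $h\neq1$. Then $w(h)\neq1$. Let $\mathcal E'$ be the finite set of those $\eta$ for which a letter of $Z_\eta$ occurs in $w(h)$, and put $X'=\bigsqcup_{\eta\in\mathcal E'}Z_\eta$. Killing the other letters gives a homomorphism
$$H\to F(X')\rtimes\prod_{\eta\in\mathcal E'}Z_\eta$$
that does not kill $h$. The target is a finitely generated RAAG. Its generators are bases of the groups $Z_\eta$, together with one letter for each $\eta\in\mathcal E'$ that commutes with the bases of the other factors. By \cite{AM} the non-abelian image of $H$ maps onto $\F_2$, a contradiction.
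\end{proof}

For a heavy edge $e$, let $\ol G_e\cong\Z*\Z/n_e$ be the central quotient of $G_e$ described in Section \ref{sec: prelim}, and let $\bar\rho_e\colon G\to\ol G_e$ be the map induced by $\rho_e$.

\begin{lemma}\label{lem: factor}
Let $I$ be an independent set meeting the heavy edge $e$. Let $\phi\colon G\to\Z/n_e$ send the vertices of $I$ to $1$ and all other vertices to $0$. Then the restriction of $\bar\rho_e$ to $\ker\phi$ factors through a free group.
\end{lemma}

\begin{proof}
Write $n=n_e$ and $e=\{a,b\}$ with $b\in I$. The group
$$F=\langle\,\alpha,\ \beta_i\ (i\in\Z/n)\mid\alpha\beta_0\,\alpha\beta_1\cdots\alpha\beta_{n-1}=1\,\rangle$$
is free, as $\beta_0$ can be eliminated. Let $G$ act on $\Z/n$ through $\phi$. Put $c(i,a)=\alpha$, $c(i,b)=\beta_i$, and $c(i,v)=1$ for $v\notin e$.

We check the relations, starting at $i$. Note that $\phi$ vanishes on every neighbor of $b$. For $v\notin e$, the two sides of the relation of an edge $\{a,v\}$ with label $2l$ both produce $\alpha^l$. For an edge $\{b,v\}$ with label $2l$ they both produce $\beta_i\cdots\beta_{i+l-1}$. For $e$ they produce cyclic permutations of the relator of $F$, and for the remaining edges they produce $1$. So $c$ extends to a cocycle, and $g\mapsto c(0,g)$ is a homomorphism $\ker\phi\to F$. Its composition with $F\to\ol G_e$, $\alpha\mapsto a$, $\beta_i\mapsto b$, is $\bar\rho_e$.
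\end{proof}

For the lower bound we use that roots are unique in free groups and in free abelian groups. So if $x\neq y$ and $x^k=y^k$ with $k\geq1$, then $\langle x,y\rangle$ is not free abelian and does not map onto $\F_2$.

\begin{proof}[Proof of Theorem \ref{thm: index}]
(1). Let $H$ be the subgroup in question, and let $P=\prod G_e\leqslant G_K$, the product being over the heavy edges of $K$. The index $[G:H]$ is a sum of indices $[P:P\cap gHg^{-1}]$, so we may assume that $G=P$. Let $\ol H$ be the image of $H$ in $\ol P=\prod\ol G_e$.

Suppose that the image of some $x\in H$ has finite order $k>1$. Then $x^k$ is central in $P$. Non-trivial torsion elements of $\ol G_e$ have finite centralizers, so the centralizer of $x$ has infinite index in $P$. Hence $x$ has an $H$-conjugate $y\neq x$, and $y^k=x^k$. This contradicts the strongest Tits alternative, so $\ol H$ is torsion-free. The subgroup $\prod\Z/n_e$ of $\ol P$ therefore acts freely on $\ol P/\ol H$. Its order divides $[\ol P:\ol H]$, which divides $[P:H]$.

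(2). Let $\phi_j\colon G\to\Z/k_j$ send $I_j$ to $1$ and the other vertices to $0$. The normal subgroup $G_1=\bigcap_j\ker\phi_j$ has index dividing $k_1\cdots k_r$. Suppose that $H\leqslant G_1$ does not map onto $\F_2$, and let $e$ be a heavy edge. Choose $j$ with $e\cap I_j\neq\emptyset$ and $n_e\mid k_j$. By Lemma \ref{lem: factor}, the restriction of $\bar\rho_e$ to $H$ factors through a free group, in which the image of $H$ must be cyclic. So $\rho_e(H)$ is cyclic modulo a central subgroup, hence abelian. By Proposition \ref{prop: abelian}, $H$ is abelian, and thus free abelian of finite rank.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: optimal}]
By Theorem \ref{thm: main}, $\iota(\Gamma)\leq\prod_en_e$. Suppose that the condition on pairs of edges holds. For each prime $p$, the union of the edges with $p\mid n_e$ is then a clique. By Theorem \ref{thm: index}(1), the $p$-part of $\prod_en_e$ divides $\iota(\Gamma)$. Hence equality holds.

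Suppose instead that $\gcd(n_e,n_{e'})>1$ and that $e\cup e'$ is not a clique. Choose distinct non-adjacent vertices $u\in e$ and $v\in e'$. Apply Theorem \ref{thm: index}(2) with $I_1=\{u,v\}$ and $k_1=\lcm(n_e,n_{e'})$, and, for every other edge $e''$, with one of its endpoints and the integer $n_{e''}$. The resulting index is smaller than the product over all edges.

If $\Gamma$ is bipartite, take one side as $I_1$, with $k_1=\lcm\{n_e\mid e\in E\}$. The matching lower bound is Theorem \ref{thm: index}(1) applied to each edge. All the upper bounds used here are attained by normal subgroups.
\end{proof}

\begin{remark}
Theorem \ref{thm: index}(2) cannot be proved by checking only the intersections with two-generator parabolic subgroups, as in the definition of an appropriate subgroup in \cite[Definition 2.6]{AF}. In $\langle a,b\mid abab=baba\rangle\times\langle t\rangle$, the kernel of the map to $\Z/2$ given by $a\mapsto0$ and $b,t\mapsto1$ is appropriate. It contains the distinct elements $abt$ and $bat$, which have the same square. So, contrary to an assertion in \cite{AF}, an appropriate subgroup can fail the strongest Tits alternative. The particular subgroup used for \cite[Theorem 1.1]{AF} does satisfy it, since it is the subgroup $G_0$ of Theorem \ref{thm: main}.
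\end{remark}

\end{document}
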